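# Quantile regression with fixed effects: minimax rates and the shortest panels that permit standard inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantile regression with unit-specific intercepts is a common model for panel data. With $n$ units observed $T$ times each, estimating the intercepts biases the common slope. Existing inference theory needs $T$ to be at least of the order of $n$, and it has not been known how short the panel can be. We answer this question for observations that are independent over time. If the error densities are $s$-Hölder near the quantile of interest, the minimax rate for the slope is, for all $n$ and $T$ and up to constant factors,
$$(nT)^{-1/2}+\big[T\min\{T,\log (nT)\}\big]^{-(s+1)/2}.$$
A centered normal limit at rate $\sqrt{nT}$ is uniformly attainable if and only if $n=o\{T^s(\log T)^{s+1}\}$. For analytic densities, the critical length is $T\asymp(\log n)^2/\log\log n$. Our estimator replaces the quantile score by a polynomial and estimates each power of the within-unit distribution function by a $U$-statistic. It has the asymptotic variance of the usual fixed effects estimator, and we give a consistent estimator of that variance.

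## 1. Introduction

Panel data allow a researcher to control for unobserved differences between units by giving each unit its own intercept. Quantile regression describes how regressors act on different parts of the outcome distribution. The model combining the two (Koenker, 2004) is widely used with longitudinal and grouped data. Because quantiles are not linear, the intercepts cannot be differenced out. Each must be learned from the $T$ observations on its unit, which leaves a bias that does not average out over the $n$ units. This is the incidental parameter problem of Neyman and Scott (1948).

The central theoretical question for this model has been how large $T$ must be relative to $n$. Kato, Galvao and Montes-Rojas (2012) proved that the fixed effects estimator is $\sqrt{nT}$-consistent and asymptotically normal (CAN) when $n^2(\log n)^3/T\to0$. Galvao, Gu and Volgushev (2020) relaxed the requirement to $n(\log T)^2/T\to0$. Galvao and Kato (2016) smoothed the objective and corrected its leading bias when $n/T$ tends to a constant, assuming several derivatives of the error density. Other approaches restrict the model (Canay, 2011; Arellano and Bonhomme, 2016; Machado and Santos Silva, 2019) or report bounds for fixed $T$ (Rosen, 2012).

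More is known for smooth likelihood models, where the bias can be corrected to first or higher order (Hahn and Newey, 2004; Dhaene and Jochmans, 2015; Dhaene and Weidner, 2023; Bonhomme, Jochmans and Weidner, 2024). That theory does not cover quantile regression, whose score is discontinuous and whose error law is unknown and varies with the unit and the regressors. To our knowledge, no estimator has been shown to be CAN in this model when $n/T\to\infty$, and no lower bound says when this is impossible. Yet most microeconomic panels have $n$ much larger than $T$.

Our starting point is an idea that Gu, Liu and Ma (2025) apply to covariate adjustment in randomized trials. They write a plug-in estimator as a $V$-statistic, trace its bias to the diagonal terms, and delete those terms without changing the asymptotic variance. We show that the same operation, performed within units and to an order that grows with $T$, is optimal for panel quantile regression.

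**Main contributions and organization.**

1) On the side of methodology, we construct a rank estimator whose scores are $U$-statistics. It is CAN when $n=o\{T^s(\log T)^{s+1}\}$ for $s$-Hölder densities, and when $\log n\le c\sqrt{T\log T}$ for analytic densities (Theorem 1). It comes with valid Wald intervals (Theorem 3).

2) On the side of theory, we prove that neither range can be improved, apart from the constant $c$, and we find the minimax rate for all $(n,T)$ (Theorem 2). For fixed $T$, the largest identified set has diameter of order $T^{-(s+1)}$ (Corollary 1).

Section 2 describes the model. Section 3 explains the bias and defines the estimator. Section 4 gives the upper and lower bounds, Section 5 treats inference, and Section 6 discusses the results. All proofs are in the Appendix.

## 2. Model and Setup

Fix $\tau\in(0,1)$, a dimension $p$ and a constant $M\ge1$. We observe $(X_{it},Y_{it})\in\mathbb R^p\times\mathbb R$ for $i\le n$ and $t\le T$, where $T\ge2$ and
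$$Y_{it}=\alpha_i+X_{it}^\top\beta+\varepsilon_{it},\qquad \Pr(\varepsilon_{it}\le0\mid X_{it})=\tau .$$
The intercepts $\alpha_i$ are arbitrary real numbers. The target is $\beta$.

**Assumption 1 (Sampling).** The $nT$ pairs are independent, and $(X_{it},Y_{it})$ has a law $P_i$ that does not depend on $t$.

**Assumption 2 (Regressors).** $|\beta|\le M$, $|X_{it}|\le M$, and $n^{-1}\sum_i\operatorname{var}(X_{i1})\succeq M^{-1}I$.

**Assumption 3 (Errors).** Given $X_{it}=x$, the error has distribution function $F_i(\cdot\mid x)$ and density $f_i(\cdot\mid x)\le M$. On $[-1/M,1/M]$, this density is at least $1/M$ and satisfies one of the following, for all $i$ and $x$:

- (H) its $C^s$ norm is at most $M$, for a given $s>0$;
- (A) its $k$th derivative is bounded by $M^{k+1}k!$ for every $k\ge0$.

The $C^s$ norm controls the derivatives up to order $\lceil s\rceil-1$ and the Hölder constant, of exponent $s-\lceil s\rceil+1$, of the last one. Thus $s=1$ means Lipschitz. We write $\mathcal P_s$ and $\mathcal P_{\rm an}$ for the two resulting classes. On $\mathcal P_{\rm an}$, constants defined through $s$ use $s=1$.

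Constants $c,C$ may depend on $s,\tau,p,M$ and on fixed tuning choices, but never on $n$, $T$ or the law. We write $R=O_P(r)$ if for each $\epsilon>0$ there is a $C$ with $\Pr(|R|>Cr)\le\epsilon$ for all $n$, $T$ and all laws in the class. An estimator $\tilde\beta$ is *uniformly CAN* if $\sqrt{nT}\,\Sigma_P^{-1/2}(\tilde\beta-\beta)\to N(0,I)$ in distribution along every sequence of laws $P$ in the class, for some uniformly bounded positive definite matrices $\Sigma_P$.

The benchmark is the fixed effects estimator, which minimizes the check loss jointly over the slope and the $n$ intercepts. Define
$$\gamma_i=\frac{E\{f_i(0\mid X_{i1})X_{i1}\}}{E f_i(0\mid X_{i1})},\qquad \Gamma_i=E\{f_i(0\mid X_{i1})(X_{i1}-\gamma_i)(X_{i1}-\gamma_i)^\top\},$$
$$L_i=\frac1T\sum_{t=1}^T(X_{it}-\gamma_i)(\tau-1\{\varepsilon_{it}\le0\}).$$
Let $\Gamma$ and $L$ be the averages of $\Gamma_i$ and $L_i$ over $i$. Put $V=nT\operatorname{var}(L)$ and $\Sigma=\Gamma^{-1}V\Gamma^{-1}$. Our assumptions keep the eigenvalues of $\Gamma$ and $V$ in $[c,C]$. In long panels, $\Sigma$ is the asymptotic variance of the fixed effects estimator (Kato et al., 2012).

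## 3. A Bias-Corrected Rank Estimator Based on $U$-Statistics

We first locate the bias. For a trial slope $b$, let $e_{it}=Y_{it}-X_{it}^\top b$. Let $G_i$ be its distribution function and $R_{it}$ its rank within unit $i$. Then $U_{it}=G_i(e_{it})$ is uniform on $[0,1]$, and ties have probability zero. Suppressing the dependence on $b$, write
$$\psi(u)=\tau-1\{u\le\tau\},\qquad m_i(u)=E(X_{it}\mid U_{it}=u),\qquad \mu_i=EX_{it}.$$
An oracle who knew $G_i$ could use the moment
$$\Psi_i(b)=E\{X_{it}\psi(U_{it})\}=\int_0^1(m_i-\mu_i)\psi ,$$
which vanishes at $b=\beta$.

Suppose for illustration that $\tau T$ is an integer. After the intercept is profiled out, the fixed effects score of unit $i$ is $T^{-1}\sum_tX_{it}\psi(\hat U_{it})$, where
$$\hat U_{it}=\frac{R_{it}-1}{T-1}=\frac1{T-1}\sum_{t'\ne t}1\{e_{it'}<e_{it}\}.$$
Put $H_i(u)=\int_0^u(m_i-\mu_i)$. Integration by parts shows that this score has mean $-EH_i(W)$ with $W\sim\mathrm{Beta}(\tau T,T-\tau T)$, whereas the oracle moment is $-H_i(\tau)$. At $b=\beta$ and for $s>1$, the difference is
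$$-\frac{\tau(1-\tau)}{2(T+1)}\,m_i'(\tau)+o(T^{-1}).$$
In general this dominates the sampling error once $n\gg T$.

The cause is easiest to see for a power $u^k$ in place of $\psi(u)$. The plug-in $\hat U_{it}^k$ is a $V$-statistic, and its diagonal terms make it biased for $U_{it}^k$. Deleting them gives
$$\frac1{(T-1)_k}\sum_{\substack{t_1,\dots,t_k\ne t\\ \text{distinct}}}\ \prod_{j=1}^k1\{e_{it_j}<e_{it}\}=\frac{(R_{it}-1)_k}{(T-1)_k},\tag{1}$$
where $(x)_k=x(x-1)\cdots(x-k+1)$. Given $(X_{it},Y_{it})$, this $U$-statistic has mean exactly $U_{it}^k$ for every $k\le T-1$.

We therefore approximate $\psi$ by a polynomial of degree at most $D\le T-1$. Fix a smooth even function $\chi$ that equals one on $[-1/2,1/2]$ and vanishes outside $[-3/4,3/4]$. Let $\check\chi(v)=(2\pi)^{-1}\int\chi(w)\cos(wv)\,dw$, and define
$$\Lambda_D(v)=D\check\chi(Dv)\Big\{\frac{\sin(v/4)}{v/4}\Big\}^D,\qquad w_D(j)=\int_{\mathbb R}\Lambda_D(v)\cos(jv)\,dv .$$
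With $\theta_\tau=\arccos(1-2\tau)$, our polynomial is the tapered Chebyshev series of $\psi$:
$$\varphi_D(u)=\tau-\frac{\theta_\tau}\pi-\frac2\pi\sum_{j=1}^Dw_D(j)\frac{\sin(j\theta_\tau)}j\cos\{j\arccos(1-2u)\}=:\sum_{k=0}^D\varphi_{D,k}u^k .$$
Replacing each power by (1) gives the rank scores and the estimating function
$$a_D(r)=\sum_{k=0}^D\varphi_{D,k}\frac{(r-1)_k}{(T-1)_k},\qquad S_i(b)=\frac1T\sum_{t=1}^T(X_{it}-\bar X_i)\,a_D(R_{it}),$$
where $\bar X_i=T^{-1}\sum_tX_{it}$. The sum $\sum_ta_D(R_{it})$ is not random, so replacing $\bar X_i$ by $\mu_i$ leaves the mean unchanged. Hence, exactly,
$$ES_i(b)=\int_0^1(m_i-\mu_i)\varphi_D.\tag{2}$$

Let $S$ and $\Psi$ be the averages of $S_i$ and $\Psi_i$, and let $\mathbb L=(T\sqrt n)^{-1}\mathbb Z^p$. The proposed estimator is
$$\hat\beta\in\arg\min\{|S(b)|:\ b\in\mathbb L,\ |b|\le2M\}.$$

**Remark 1.** The estimator sees the outcomes only through within-unit ranks of residuals, so its distribution does not depend on the intercepts. The link between quantile regression and rank scores is due to Gutenbrunner and Jurečková (1992).

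## 4. Statistical Properties of the Corrected Estimator

### 4.1 The estimating function

Throughout this subsection $\sqrt T\le D\le T-1$. Set
$$\kappa=\tfrac14\min\{s,\tfrac12\},\qquad \delta_0=\frac1{4M^2},\qquad K=\exp(C_0D^2/T),\quad C_0=64\mathrm e^2 .$$
Let $B_D=D^{-(s+1)}$ on $\mathcal P_s$. On $\mathcal P_{\rm an}$, let $B_D=\exp(-c_1D)$ for a sufficiently small constant $c_1>0$.

**Proposition 1.** *Under Assumptions 1–3, the following hold.*

*(a) $|ES_i(b)-\Psi_i(b)|$ is at most $C/D$ for all $b$, and at most $CB_D$ if $|b-\beta|\le\delta_0$.*

*(b) $|\Psi(b)|\ge c|b-\beta|$ if $|b|\le2M$. Also, $|\Psi_i(b)+\Gamma_i(b-\beta)|\le C|b-\beta|^{1+4\kappa}$ if $|b-\beta|\le\delta_0$.*

**Proposition 2.** *Under Assumptions 1–3, the following bounds hold in $L^q$ for each $q\ge2$.*

*(a) $\|S_i(b)-ES_i(b)\|_q\le C_qKT^{-1/2}$ for all $b$.*

*(b) $\|S_i(b)-ES_i(b)-L_i\|_q\le C_qKT^{-1/2-\kappa}$ if $|b-\beta|\le\min\{T^{-1/4},\delta_0\}$.*

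Raising $D$ lowers the bias and increases $K$. In part (b), however, $K$ multiplies only a remainder that is smaller than $L_i$ by a power of $T$. We can therefore take $D$ of order $\sqrt{T\log T}$ at no first-order cost in variance.

### 4.2 The estimator

Fix $0<c_0\le\kappa/\{128C_0(s+1)\}$ and define
$$D(z)=\min\Big\{T-1,\ \big\lceil\sqrt{T(1+c_0\log z)}\big\rceil\Big\},$$
$$\rho_{n,T}=(nT)^{-1/2}+\big[T\min\{T,\log(nT)\}\big]^{-(s+1)/2}.$$

**Theorem 1.** *Under Assumptions 1–3, the following hold.*

*(a) On $\mathcal P_s$, with $D=D(nT)$, we have $\hat\beta-\beta=O_P(\rho_{n,T})$.*

*(b) On either class, with $D=D(T)$,*
$$\hat\beta-\beta=\Gamma^{-1}L+O_P\{B_D+T^{-\kappa/4}(nT)^{-1/2}\}.$$

*(c) With $D=D(T)$, the estimator is uniformly CAN with variance $\Sigma$, provided that $T\to\infty$ and*
$$n=o\{T^s(\log T)^{s+1}\}\ \text{ on }\mathcal P_s,\qquad \log n\le c_1\sqrt{c_0T\log T}\ \text{ on }\mathcal P_{\rm an}.\tag{3}$$

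For Lipschitz densities, (3) allows $n=o\{T(\log T)^2\}$, compared with $n=o\{T/(\log T)^2\}$ in Galvao et al. (2020). Each further derivative multiplies the admissible $n$ by $T\log T$.

### 4.3 Matching lower bounds

**Theorem 2.** *There is an $M_0=M_0(s,\tau,p)$ such that the following hold for $M\ge M_0$, with infima taken over all estimators.*

*(a) For all $n\ge1$ and $T\ge2$, $\inf_{\tilde\beta}\sup_{\mathcal P_s}\Pr(|\tilde\beta-\beta|\ge c\rho_{n,T})\ge1/4$.*

*(b) If $nT\to\infty$ and $n/\{T^s(\log T)^{s+1}\}$ does not tend to zero, no estimator is uniformly CAN on $\mathcal P_s$.*

*(c) There is a $C$ such that, if $T\ge C$ and $\log n\ge C\sqrt{T\log T}$, then*
$$\inf_{\tilde\beta}\sup_{\mathcal P_{\rm an}}\Pr\big(|\tilde\beta-\beta|\ge\tfrac12n^{-1/2}\big)\ge1/4 .$$

Thus $\rho_{n,T}$ is the minimax rate on $\mathcal P_s$. It has three regimes.

| Number of units | Minimax rate |
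|---|---|
| $n\lesssim T^s(\log T)^{s+1}$ | $(nT)^{-1/2}$ |
| $n\gtrsim T^s(\log T)^{s+1}$ and $\log n\lesssim T$ | $\{T\log(nT)\}^{-(s+1)/2}$ |
| $\log n\gtrsim T$ | $T^{-(s+1)}$ |

On $\mathcal P_{\rm an}$, the rate $(nT)^{-1/2}$ is lost at $\log n\asymp\sqrt{T\log T}$, that is, at $T\asymp(\log n)^2/\log\log n$.

The last row of the table reflects a failure of identification. Call a distribution $\Pi$ over unit laws a *population* if each of these laws belongs to $\mathcal P_s$ with $n=1$ and all share one slope $\beta(\Pi)$.

**Corollary 1.** *For $M\ge M_0$, the supremum of $|\beta(\Pi)-\beta(\Pi')|$ over populations with $\int P^{\otimes T}d\Pi=\int P^{\otimes T}d\Pi'$ lies between $cT^{-(s+1)}$ and $CT^{-(s+1)}$.*

**Remark 2.** Pairing polynomial approximation with moment matching goes back to Lepski, Nemirovski and Spokoiny (1999); see also Cai and Low (2011) and Wu and Yang (2016). The resolutions $1/T$ and $(T\log n)^{-1/2}$ occur in the estimation of a binomial mixing distribution (Tian, Kong and Valiant, 2017; Vinayak et al., 2019). The latter paper bounds the Bernstein coefficients of a polynomial with an exponential factor like our $K$. Lemma 2 below is a localized bound of this kind, and the localization is what preserves the variance $\Sigma$. Recent high-order $U$-statistic corrections treat smooth functionals (Chang and Kuchibhotla, 2026; Liu et al., 2026). A recent preprint (arXiv:2612.35086) studies minimax rates for the related problem of estimating Wasserstein barycenters.

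## 5. Valid Inference with the Corrected Estimator

We estimate the two components of $\Sigma$ separately. Let $\iota_j$ be the $j$th unit vector and $h_0=\lceil\sqrt{nT}\rceil/(T\sqrt n)$. Define
$$\hat\Gamma\iota_j=\frac{S(\hat\beta)-S(\hat\beta+h_0\iota_j)}{h_0},\qquad \hat V=\frac Tn\sum_{i=1}^nS_i(\hat\beta)S_i(\hat\beta)^\top,\qquad\hat\Sigma=\hat\Gamma^{-1}\hat V(\hat\Gamma^{-1})^\top .$$
No unit-specific density needs to be estimated.

**Theorem 3.** *Let $D=D(T)$ and let $n,T\to\infty$ subject to (3). Along every sequence of laws in the class, the following hold.*

*(a) $\hat\Sigma-\Sigma\to0$ in probability.*

*(b) For each $v\ne0$, the interval $v^\top\hat\beta\pm z_{1-a/2}\{v^\top\hat\Sigma v/(nT)\}^{1/2}$ covers $v^\top\beta$ with probability tending to $1-a$.*

## 6. Discussion

The panel length needed for standard inference is governed by the smoothness of the error density near one quantile. A rank statistic built from within-unit $U$-statistics attains the limit.

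**Practical recommendation.** We have not optimized constants, and the admissible $c_0$ is very small. The choice $D=\lceil\sqrt T\rceil$ needs no knowledge of $s$. By (A.5) below, it gives a CAN estimator when $n=o(T^s)$, for every $s$, and so loses only the logarithmic factor. It is a natural default. We have not studied finite-sample performance.

**Extensions.** The lower bounds apply to any larger model, including models with serial dependence. The upper bounds use independence over time through (1). The optimal rate under serial dependence remains open.

**Other future directions.** It would be useful to allow time effects and a growing number of regressors, and to find the exact constant in the analytic threshold.

# Appendix

Appendix A proves the results in the main text, using three lemmas proved in Appendix B. Throughout, $\delta=b-\beta$, $\nu=(nT)^{-1/2}$ and $x_r=(r-1)/(T-1)$.

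## A. Proofs of the Main Results

### A.1 Proof of Proposition 1

Fix a unit and drop its index. Ranks do not depend on the intercept, so take $\alpha=0$. Then $G(y)=EF(y+X^\top\delta\mid X)$ is continuous, and $G(-M|\delta|)\le\tau\le G(M|\delta|)$. Choose $y_\tau$ with $G(y_\tau)=\tau$ and $|y_\tau|\le M|\delta|$. With $Z=y_\tau+X^\top\delta$, we have almost surely
$$|Z|\le2M|\delta|,\qquad\psi(U)=\tau-1\{\varepsilon\le Z\}.$$

(a) By (2), the difference equals $\int(m-\mu)(\varphi_D-\psi)$. Since $|m|\le M$, Lemma 1(a) bounds it by $C/D$.

Now let $|\delta|\le\delta_0$. For $|y|\le1/(2M)$,
$$G'(y)=Ef(y+X^\top\delta\mid X)\ge\frac1M,\qquad m(G(y))=\frac{E\{Xf(y+X^\top\delta\mid X)\}}{G'(y)}.\tag{A.1}$$
Because $|y_\tau|\le1/(4M)$, the image of this interval under $G$ contains $[\tau-\delta_0,\tau+\delta_0]$.

Under (H), the numerator and denominator in (A.1) have bounded $C^s$ norms, and $G^{-1}$ has bounded $C^{s+1}$ norm. So $m$ has bounded $C^s$ norm on $[\tau-\delta_0,\tau+\delta_0]$. Under (A), the numerator and denominator are bounded and holomorphic on a disc of fixed radius about $y_\tau$. By the holomorphic inverse function theorem, $m$ is bounded and holomorphic on a disc of fixed radius about $\tau$. In both cases, apply Lemma 1(b) to each coordinate of $m-\mu$.

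(b) We have $\Psi_i(b)=-E[X\{F(Z\mid X)-\tau\}]$ and $E\{F(Z\mid X)-\tau\}=0$. If $|b|\le2M$, then $|Z|\le6M^2$, and
$$-\delta^\top\Psi_i(b)=E[Z\{F(Z\mid X)-F(0\mid X)\}]\ge M^{-1}E\{|Z|\min(|Z|,M^{-1})\}\ge cEZ^2 .$$
Since $EZ^2\ge\delta^\top\operatorname{var}(X)\delta$, averaging over units gives the first claim.

For $|\delta|\le\delta_0$, substitute $F(Z\mid X)-\tau=f(0\mid X)Z+O(|\delta|^{1+4\kappa})$ into the two identities. The second gives $y_\tau=-\gamma_i^\top\delta+O(|\delta|^{1+4\kappa})$. The first then gives $\Psi_i(b)=-\Gamma_i\delta+O(|\delta|^{1+4\kappa})$. ∎

### A.2 Proof of Proposition 2

Put $\Delta_t=a_D(R_t)-\psi(U_t)$ and $\bar a=T^{-1}\sum_ra_D(r)$. For any constant vector $\gamma$,
$$S_i(b)=\frac1T\sum_t(X_t-\gamma)\psi(U_t)+\frac1T\sum_t(X_t-\gamma)\Delta_t-(\bar X-\gamma)\bar a=:I_1+I_2-I_3 .$$

Let $W=T^{-1/2}+\max_t|U_t-x_{R_t}|$. The Dvoretzky–Kiefer–Wolfowitz inequality gives $\|W\|_q\le C_qT^{-1/2}$ for every $q$. If $\psi(U_t)\ne\psi(x_{R_t})$, then $|x_{R_t}-\tau|\le W$. Lemma 2 therefore gives
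$$|\Delta_t|\le CK(1+D|x_{R_t}-\tau|)^{-2}+1\{|x_{R_t}-\tau|\le W\}.$$
The ranks are a permutation of $1,\dots,T$, and $T^{-1}\sum_r(1+D|x_r-\tau|)^{-3/2}\le C/D\le CW$. Using $|U_t-\tau|\le|x_{R_t}-\tau|+W$ and $4\kappa\le1/2$, we obtain
$$\frac1T\sum_t|\Delta_t|\le CKW,\qquad\frac1T\sum_t\Delta_t^2\le CK^2W,\qquad\frac1T\sum_t|U_t-\tau|^{4\kappa}|\Delta_t|\le CKW^{1+4\kappa}.$$
Also $|\bar a|\le CK/D$, because $\sum_r\psi(x_r)=O(1)$. Below we use that centering at most doubles an $L^q$ norm.

(a) Take $\gamma=0$. Then $I_1$ is an average of bounded i.i.d. terms, and $|I_2|+|I_3|\le CKW$.

(b) Take $\gamma=m(\tau)$. First, $\|I_3-EI_3\|_q\le C_qK/(D\sqrt T)\le C_qK/T$.

In $I_2$, split $X_t-\gamma$ into $X_t-m(U_t)$ and $m(U_t)-m(\tau)$. Given $U_1,\dots,U_T$, the first pieces are independent, bounded and centered, and the $\Delta_t$ are fixed. By Hoeffding's inequality, their contribution has $L^q$ norm at most $C_qT^{-1}\|(\sum_t\Delta_t^2)^{1/2}\|_q\le C_qKT^{-3/4}$. By (A.1) and boundedness, $|m(u)-m(\tau)|\le C|u-\tau|^{4\kappa}$ on $[0,1]$. So the second pieces contribute at most $C_qKT^{-1/2-2\kappa}$.

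Finally, (A.1) gives $|m(\tau)-\gamma_i|\le C|\delta|^{4\kappa}$. The indicators $1\{\varepsilon\le Z\}$ and $1\{\varepsilon\le0\}$ differ with probability at most $C|\delta|$. Thus $I_1-L_i$ is an average of bounded i.i.d. terms with second moment at most $C|\delta|^{8\kappa}\le CT^{-2\kappa}$. Since $EL_i=0$, Bernstein's inequality gives $\|I_1-EI_1-L_i\|_q\le C_q(T^{-1/2-\kappa}+T^{-1})$. ∎

### A.3 Proof of Theorem 1

*Step 1: uniform bounds.* The sum of $(1+T\sqrt n|b-\beta|)^{-(p+1)}$ over $b\in\mathbb L$ is bounded. Take $q=(p+1)/\kappa$ and bound a supremum by a sum of $q$th powers. For any random variables $Z(b)$ indexed by a subset of $\mathbb L$, this gives
$$\Big\|\sup_b\frac{|Z(b)|}{T^{\kappa/2}(1+|\delta|/\nu)^{1/2}}\Big\|_q\le\Big\|\sup_b\frac{|Z(b)|}{(1+T\sqrt n|\delta|)^{\kappa}}\Big\|_q\le C\sup_b\|Z(b)\|_q.\tag{A.2}$$

By the Marcinkiewicz–Zygmund inequality, averaging over the independent units multiplies the bounds of Proposition 2 by $C_qn^{-1/2}$. Combine this with (A.2) and Proposition 1. For large $T$, there is a random variable $\Xi\ge1$ with $\|\Xi\|_q\le C$ such that, for all $b\in\mathbb L$,
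$$|S(b)-\Psi(b)|\le C/D+\Xi KT^{\kappa/2}\{\nu(\nu+|\delta|)\}^{1/2},\tag{A.3}$$
and, for all $b\in\mathbb L$ with $|\delta|\le T^{-1/4}$,
$$|S(b)+\Gamma\delta-L|\le CB_D+C\,\Xi\, T^{-\kappa/2}(K^2\nu+|\delta|).\tag{A.4}$$
In (A.4) we used $K\{\nu(\nu+|\delta|)\}^{1/2}\le K^2\nu+|\delta|$ and $|\delta|^{4\kappa}\le T^{-\kappa}$.

*Step 2: an expansion.* We claim that, if $K^2\le C\sqrt n\,T^{\kappa/4}$, then
$$\hat\beta-\beta-\Gamma^{-1}L=O_P(\zeta),\qquad\zeta=B_D+T^{-\kappa/2}K^2\nu.\tag{A.5}$$

Fix $\epsilon>0$. Choose $A$ so that the event $\{\Xi\le A,\ |L|\le A\nu\}$ has probability at least $1-\epsilon$, and work on this event, with constants depending on $A$. We may assume that $T$ exceeds a large constant. Otherwise $\zeta$ is bounded below and the left side of (A.5) is bounded. Note that $\zeta\le CT^{-1/2}$.

Let $b^*$ be a lattice point nearest to $\beta+\Gamma^{-1}L$. Then $|b^*-\beta|\le C\nu$ and $|\Gamma(b^*-\beta)-L|\le C\nu T^{-1/2}$. In particular $|b^*|\le2M$, so (A.4) gives $|S(\hat\beta)|\le|S(b^*)|\le C\zeta$.

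Put $\hat\delta=\hat\beta-\beta$. Proposition 1(b), (A.3) and the arithmetic–geometric mean inequality give
$$c|\hat\delta|\le CT^{-1/2}+CK^2T^\kappa\nu+\tfrac c2(\nu+|\hat\delta|).$$
Since $\kappa\le1/8$, it follows that $|\hat\delta|\le CT^{-1/2+5\kappa/4}\le T^{-1/4}$. Hence (A.4) applies at $\hat\beta$, and
$$|\Gamma\hat\delta-L|\le C\zeta+CT^{-\kappa/2}|\hat\delta|\le C\zeta+CT^{-\kappa/2}|\Gamma\hat\delta-L| .$$
Absorbing the last term proves (A.5).

*Step 3: choice of degree.* For $D=D(z)$ we have $D^2/T\le4(1+c_0\log z)$, so $K^2\le Cz^{\kappa/\{16(s+1)\}}$. Step 2 therefore applies for both $z=T$ and $z=nT$.

With $z=T$ we have $K^2\le CT^{\kappa/4}$, which gives (b). Under (3), $B_D=o(\nu)$. Part (c) then follows from Lyapunov's theorem, because $L$ is an average of $nT$ independent, bounded and centered terms.

With $z=nT$ we have $D^2\asymp T\min\{T,\log(nT)\}$. If $nT\le T^{4(s+1)}$, then $K^2\le CT^{\kappa/4}$. Otherwise $K^2\nu\le C(nT)^{-1/4}\le CT^{-(s+1)}\le CB_D$. In both cases $\zeta\le C\rho_{n,T}$. Since $L=O_P(\nu)$, this proves (a). ∎

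### A.4 Proof of Theorem 2 and Corollary 1

*The construction.* Let $X$ have independent Bernoulli$(1/2)$ coordinates. Put $\tau_0=\min(\tau,1-\tau)$. Fix a smooth function $\eta$, compactly supported in $(-\tau_0,\tau_0)$ and equal to one on $[-\tau_0/2,\tau_0/2]$. For a small constant $c_*$, and for $|\xi|\le c_*$, $0<h\le c_*$ and $|\lambda|\le c_*h$, define the law $P_{\xi,\lambda}$ by
$$\Pr(Y\le y\mid X=x)=\tau+y-\eta(y)\{\xi+\lambda x_1\cos(\pi y/h)\},\qquad-\tau\le y\le1-\tau .$$
Its conditional density lies in $[1/2,3/2]$ on this interval.

Fix $0<\lambda_0\le c_*h$. Let $b_0\in[\lambda_0/2,\lambda_0]$ solve $b_0=\lambda_0\cos(\pi b_0/h)$. For an integer $j$ with $|hj|\le c_*$, the law $P_{hj,\pm(-1)^j\lambda_0}$ has conditional $\tau$-quantile $hj\pm b_0x_1$. Its slope is therefore $\pm b_0\iota_1$, whatever the value of $j$.

On $[-\tau_0/2,\tau_0/2]$, the density is $1+\lambda x_1(\pi/h)\sin(\pi y/h)$. For large $M$, Assumptions 2 and 3(H) thus hold if $\lambda_0\le h^{s+1}$. Assumption 3(A) holds if $\lambda_0\le\mathrm e^{-\pi/h}$, because $(\pi/h)^{k+1}\le(k+1)!\,\mathrm e^{\pi/h}$.

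Let $k_0\in[2,2T]$ be even. Let $J$ be half the sum of $k_0$ independent random signs, and let $h=c_2(Tk_0)^{-1/2}$ for a small constant $c_2\le c_*$. Then $J$ is an integer and $|hJ|\le c_*$. Define
$$Q_\pm=E_J\big[P_{hJ,\pm(-1)^J\lambda_0}^{\otimes T}\big].\tag{A.6}$$
Drawing $J$ independently for each unit shows that $Q_\pm^{\otimes n}$ is a mixture of laws with slope $\pm b_0\iota_1$. When these laws lie in the class, Le Cam's two-point inequality gives, for every estimator,
$$\sup\Pr(|\tilde\beta-\beta|\ge b_0)\ge\tfrac12\{1-\mathrm{TV}(Q_+^{\otimes n},Q_-^{\otimes n})\}.\tag{A.7}$$

(a) Let $k_0$ be the smallest even integer not below $\min\{T,2\log_2(nT)\}$, and let $\lambda_0=ch^{s+1}$ with $c$ small. By Lemma 3 and subadditivity, the distance in (A.7) is at most $1/(2nT)$. Moreover, $b_0\asymp[T\min\{T,\log(nT)\}]^{-(s+1)/2}$. This gives the second term of $\rho_{n,T}$.

For the first term, take $h=c_*$ and $\lambda_0=c\nu$. Give every unit the law $P_{0,\lambda_0}$, or give every unit the law $P_{0,-\lambda_0}$. The Kullback–Leibler divergence between the two samples is at most $CnT\lambda_0^2=Cc^2$. For small $c$, Pinsker's inequality and the same two-point bound finish the proof.

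(b) Pass to a subsequence with $n\ge cT^s(\log T)^{s+1}$, and use the first pair of mixtures from (a). Then $\sqrt{nT}\,b_0$ is bounded away from zero. Indeed, $\log(nT)\asymp\log T$ if $n\le T^{2s+1}$, and otherwise it suffices that $b_0\ge cT^{-(s+1)}$.

Suppose that $\tilde\beta$ were uniformly CAN. Then $\Pr(\tilde\beta_1\le b_0)$ would tend to $1/2$ under $Q_+^{\otimes n}$ and have lower limit above $1/2$ under $Q_-^{\otimes n}$. This is impossible, since their total variation distance tends to zero.

(c) Let $k_0$ be the smallest even integer not below $4\log_2T$, and let $\lambda_0=n^{-1/2}$. Then $1/h\asymp\sqrt{T\log T}$. For large $C$, the hypothesis gives $\lambda_0\le\mathrm e^{-\pi/h}$ and hence $T\lambda_0/h\le c_*$. By Lemma 3, $n\chi^2(Q_+,Q_-)\le Ck_0/T$, which is small for large $T$. So the distance in (A.7) is at most $1/2$, while $b_0\ge n^{-1/2}/2$. ∎

For Corollary 1, take the even $k_0\in\{T,T+1\}$ and $\lambda_0=ch^{s+1}$. Lemma 3 gives $Q_+=Q_-$, while $b_0\asymp T^{-(s+1)}$. This is the lower bound. For the upper bound, choose $n$ so large that $\rho_{n,T}\le2T^{-(s+1)}$. Apply Theorem 1(a) conditionally on the unit laws. Under the common distribution of the data, $\hat\beta$ is within $CT^{-(s+1)}$ of $\beta(\Pi)$ with probability at least $2/3$, and likewise of $\beta(\Pi')$. These two events intersect. ∎

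### A.5 Proof of Theorem 3

Here $K^2\le CT^{\kappa/4}$, $B_D=o(\nu)$, $\hat\beta-\beta=O_P(\nu)$ and $\nu\le h_0\le2T^{-1/2}$. Both $\hat\beta$ and $\hat\beta+h_0\iota_j$ lie in $\mathbb L$. Applying (A.4) at these two points gives $\hat\Gamma-\Gamma=o_P(1)$.

For $b\in\mathbb L$ with $|\delta|\le T^{-1/4}$, let
$$Z(b)^2=\frac Tn\sum_i|S_i(b)-ES_i(b)-L_i|^2.$$
Proposition 2(b) and Minkowski's inequality give $\|Z(b)\|_q\le CKT^{-\kappa}$. By (A.2), $Z(\hat\beta)=O_P(KT^{-\kappa/2})=o_P(1)$.

By Proposition 1, $\sqrt T\max_i|ES_i(b)|\le C\sqrt T(|\delta|+B_D)$, which is $O_P(n^{-1/2})$ at $b=\hat\beta$. Therefore $(T/n)\sum_i|S_i(\hat\beta)-L_i|^2=o_P(1)$.

The vectors $\sqrt TL_i$ are independent with bounded fourth moments, so $(T/n)\sum_iL_iL_i^\top-V=o_P(1)$. The Cauchy–Schwarz inequality now gives $\hat V-V=o_P(1)$, which proves (a). Part (b) follows from Theorem 1(c) and Slutsky's lemma. ∎

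## B. Supporting Technical Results

### B.1 The polynomial score

**Lemma 1.** *(a) For $u\in[0,1]$,*
$$|\varphi_D(u)-\psi(u)|+D^{-1}|\varphi_D'(u)|\le C(1+D|u-\tau|)^{-2}.$$

*(b) Let $g$ be bounded on $[0,1]$ with $\int g=0$. If $g$ is $C^s$ on an interval about $\tau$, then $|\int g(\varphi_D-\psi)|\le CD^{-(s+1)}$. If $g$ agrees near $\tau$ with a bounded holomorphic function on a disc about $\tau$, the bound is $C\mathrm e^{-cD}$. The constants depend on $g$ only through the stated norms and the size of the interval or disc.*

*Proof.* Let $\upsilon_1,\dots,\upsilon_D$ be independent and uniform on $[-1/4,1/4]$. For real $j$, we have $w_D(j)=E\chi\{(j+\upsilon_1+\dots+\upsilon_D)/D\}$. This equals one for $|j|\le D/4$ and zero for $|j|\ge D$. Hence $\Lambda_D$ integrates to one, and all its higher moments vanish. Since $\check\chi$ is a Schwartz function, for every $A$,
$$|\Lambda_D(v)|+D^{-1}|\Lambda_D'(v)|\le C_AD(1+D|v|)^{-A}.$$

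Put $u(\theta)=\sin^2(\theta/2)$ and $\Phi=\varphi_D\circ u$. Comparing Fourier coefficients gives $\Phi=\Lambda_D*(\psi\circ u)$, so
$$\Phi'(\theta)=\sum_{l\in\mathbb Z}\{\Lambda_D(\theta-\theta_\tau+2\pi l)-\Lambda_D(\theta+\theta_\tau+2\pi l)\}.\tag{B.1}$$

(a) For $\theta\in[0,\pi]$, the nearest jump of $\psi\circ u$ is at distance $|\theta-\theta_\tau|\ge2|u(\theta)-\tau|$. The decay of $\Lambda_D$ gives the bound on $\varphi_D-\psi$.

By (B.1), $|\Phi^{(j)}(\theta)|\le CD^j(1+D|\theta-\theta_\tau|)^{-3}$ for $j=1,2$. Also $\varphi_D'(u(\theta))=2\Phi'(\theta)/\sin\theta$. On $[\theta_\tau/2,(\pi+\theta_\tau)/2]$ the sine is bounded below, which gives the derivative bound. On the rest of $[0,\pi]$ we have $|\Phi''|\le C/D$ and $\Phi'(0)=\Phi'(\pi)=0$, so $|\varphi_D'|\le C/D$.

(b) Let $H(u)=\int_0^ug$, and let $\tilde H$ be the odd $2\pi$-periodic function equal to $H\circ u$ on $[0,\pi]$. Since $H(0)=H(1)=0$, integration by parts and (B.1) give
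$$\int g(\varphi_D-\psi)=\tilde H(\theta_\tau)-\int_{\mathbb R}\Lambda_D(v)\tilde H(\theta_\tau+v)\,dv=-\int_{\mathbb R}\Lambda_D(v)R(v)\,dv .$$
Here $R$ is the remainder of $\tilde H(\theta_\tau+v)$ after any of its Taylor polynomials at $v=0$.

In the Hölder case, use degree $\lceil s\rceil$. The function $\tilde H$ is bounded, and is $C^{s+1}$ near $\theta_\tau$. Hence $|R(v)|\le C|v|^{s+1}$ on $\mathbb R$, and the integral is $O(D^{-(s+1)})$.

In the analytic case, $\tilde H$ extends boundedly and holomorphically to a disc of some radius $2v_0$ about $\theta_\tau$. Use degree $l-1$, where $1\le l\le D$. Cauchy's estimates give $|R(v)|\le C2^{-l}$ for $|v|\le v_0$, and $|R(v)|\le C(|v|/v_0)^l$ otherwise. Let $\varrho<1$ be the supremum of $|\sin(v/4)/(v/4)|$ over $|v|\ge v_0$. The integral is at most
$$C2^{-l}+C(4/v_0)^l\varrho^{D-l}.$$
Take $l=\lceil cD\rceil$ with $c$ small. ∎

### B.2 The $U$-statistic scores

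**Lemma 2.** *For $1\le D\le T-1$ and $1\le r\le T$,*
$$|a_D(r)-\psi(x_r)|\le CK(1+D|x_r-\tau|)^{-2}.$$

*Proof.* Write $N=T-1$, $j=r-1$, $x=j/N$, $\sigma^2=x(1-x)$ and $\omega=(1+D|x-\tau|)^{-2}$. By Lemma 1(a), it suffices to bound $|a_D(r)-\varphi_D(x)|$. This vanishes if $x\in\{0,1\}$, so assume $\sigma>0$.

Let $\mathcal U$ be the linear map that sends $u^k$ to $(j)_k/(N)_k$ for $k\le N$, and let $A_k=\mathcal U[(u-x)^k]$. Then
$$a_D(r)-\varphi_D(x)=\sum_{k=1}^D\frac{\varphi_D^{(k)}(x)}{k!}A_k .\tag{B.2}$$

We first bound $A_k$. The binomial theorem gives $\mathcal U[(a+bu)^N]=a^{N-j}(a+b)^j$. Hence
$$\sum_{k=0}^N\binom NkA_kz^k=\{1+z(1-x)\}^j(1-zx)^{N-j}.$$
Apply $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$ to each factor. The linear terms cancel, so the modulus is at most $\exp(N\sigma^2|z|^2/2)$. Cauchy's estimate at $|z|^2=k/(N\sigma^2)$, together with $\binom Nk\ge(N/k)^k$, gives
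$$|A_k|\le(\mathrm e\sigma^2k/N)^{k/2}.\tag{B.3}$$

Next, every polynomial $Q$ of degree at most $d$ satisfies
$$|Q(x+z)|\le\mathrm e^{d|z|/\sigma}\sup_{[0,1]}|Q|,\qquad z\in\mathbb C.\tag{B.4}$$
To see this, write $x+z=\sin^2(\theta/2)$ with $\theta$ complex. Use $|x+z|\le x+\operatorname{Re}z+|z|^2/(2x)$ and the analogous bound for $|1-x-z|$ to get
$$\cosh(\operatorname{Im}\theta)=|x+z|+|1-x-z|\le1+\frac{|z|^2}{2\sigma^2}.$$
So $|\operatorname{Im}\theta|\le|z|/\sigma$. By the maximum principle, the trigonometric polynomial $Q(\sin^2(\theta/2))$ is at most $\mathrm e^{d|\operatorname{Im}\theta|}$ times its supremum on $\mathbb R$. This proves (B.4).

The polynomials $\varphi_D'(u)$ and $D^2(u-\tau)^2\varphi_D'(u)$ have degree at most $2D$. By Lemma 1(a), both are bounded by $CD$ on $[0,1]$. Apply (B.4) to each, and use $1+D|x-\tau|\le(1+D|x+z-\tau|)(1+D|z|)$ and $\sigma\le1/2$. This gives $|\varphi_D'(x+z)|\le CD\omega\,\mathrm e^{3D|z|/\sigma}$, and therefore
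$$|\varphi_D(x+z)-\varphi_D(x)|\le C\omega\,\mathrm e^{4D|z|/\sigma}.$$
Cauchy's estimate at $|z|=k\sigma/(4D)$ yields $|\varphi_D^{(k)}(x)|/k!\le C\omega\{4\mathrm eD/(k\sigma)\}^k$.

Put $y=16\mathrm e^3D^2/N$. By (B.2), (B.3) and the inequality $(w/k)^k\le\mathrm e^{w/\mathrm e}$,
$$|a_D(r)-\varphi_D(x)|\le C\omega\sum_{k\ge1}2^{-k}(4y/k)^{k/2}\le C\omega\exp(32\mathrm e^2D^2/N)\le C\omega K.\qquad∎$$

### B.3 The distance between the mixtures

**Lemma 3.** *If $c_2$ is small enough, the mixtures (A.6) satisfy*
$$\|Q_+-Q_-\|_1\le C\frac{T\lambda_0}h\,2^{-k_0}\,1\{k_0<T\}.$$
*If also $T\lambda_0/h\le1$, then $\chi^2(Q_+,Q_-)\le C(T\lambda_0/h)^22^{-k_0}$.*

*Proof.* Separating even and odd values of $J$ gives
$$Q_+-Q_-=\int_{-\lambda_0}^{\lambda_0}\frac{\partial}{\partial\lambda}E_J\big[(-1)^JP_{hJ,\lambda}^{\otimes T}\big]\,d\lambda .$$
The signed measure $\partial P_{\xi,\lambda}/\partial\lambda$ does not depend on $\xi$, and its $L^1$ norm is at most $C/h$. By the product rule,
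$$\|Q_+-Q_-\|_1\le C\frac{T\lambda_0}h\sup_{|\lambda|\le\lambda_0}\big\|E_J\big[(-1)^JP_{hJ,\lambda}^{\otimes(T-1)}\big]\big\|_1 .$$

We have $dP_{\xi,\lambda}/dP_{0,\lambda}=1+\xi\ell$, where $\ell$ has mean zero under $P_{0,\lambda}$ and $|\ell|\le C_1:=2\sup|\eta'|$. Let $d_k=E\{(-1)^JJ^k\}$. This is a multiple of a $k_0$th finite difference of a polynomial of degree $k$, so $d_k=0$ for $k<k_0$. Khintchine's inequality gives $|d_k|\le(kk_0)^{k/2}$ for $k\ge k_0$.

Expand $\prod_{t<T}(1+hJ\ell_t)$. Products of the $\ell_t$ over distinct subsets are orthogonal under $P_{0,\lambda}^{\otimes(T-1)}$. By the Cauchy–Schwarz inequality, the square of the last $L^1$ norm is at most
$$\sum_{k=k_0}^{T-1}\binom{T-1}k(C_1h)^{2k}(kk_0)^k\le\sum_{k=k_0}^{T-1}(\mathrm eC_1^2c_2^2)^k\le2\cdot4^{-k_0}\,1\{k_0<T\},$$
provided that $\mathrm eC_1^2c_2^2\le1/4$. This proves the first claim.

For the second, $|\log(dP_{\xi,\lambda_0}/dP_{\xi,-\lambda_0})|\le C\lambda_0/h$ for every $\xi$. So $|dQ_+/dQ_--1|\le CT\lambda_0/h$ when $T\lambda_0/h\le1$. The claim follows from
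$$\chi^2(Q_+,Q_-)\le\sup|dQ_+/dQ_--1|\cdot\|Q_+-Q_-\|_1 .\qquad∎$$
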